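\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\G{\mathbf{G}}
\def\T{\mathbf{T}}
\def\PP{\mathcal{P}}
\def\SL{\mathrm{SL}}
\def\Fix{\mathrm{Fix}}
\def\Fr{\mathrm{Fr}}
\def\Int{\mathrm{Int}}
\def\ent{\mathrm{ent}}
\def\bs{\backslash}

\begin{document}
\centerline{\bf NON-ALGEBRAIC MEASURES AND MINIMAL SETS}
\centerline{\bf FOR DIAGONAL ACTIONS ON ARITHMETIC QUOTIENTS}
\centerline{\bf IN POSITIVE CHARACTERISTIC}
\vskip 0.5 cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} Conjectures of Margulis and of Katok and Spatzier predict that
the ergodic measures and the bounded orbit closures of a diagonal action of
higher rank are algebraic. Over function fields, exceptional orbits were known
for a few non-uniform lattices. We show that in characteristic $p$ the
prediction on measures fails on every congruence quotient of a simply connected
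simple group, provided that the group is quasi-split or that $p$ does not divide
the order of its centre. When the quotient is compact, we also construct
uncountably many non-algebraic minimal sets.
\vskip 0.5 cm
\noindent{\bf 1. Introduction and results}
\par Let $\Gamma$ be an irreducible lattice in a semisimple group $G$, and let
$A$ be a maximal split torus. In rank one, $A$ has a great variety of invariant
sets and measures on $\Gamma\bs G$. In higher rank, Margulis [14] and Katok and
Spatzier [9] conjectured that they are all of algebraic origin, unless they come
from a rank one factor of a closed orbit of a subgroup, as in the example of Rees
(see [4]). For measures of positive entropy, central cases were proved by
Lindenstrauss [12] and by Einsiedler, Katok and Lindenstrauss [5]. For tori which
are not maximal there are counterexamples to the statement on orbits, due to
Maucourant [15]. We study maximal tori over function fields.

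\par Let $K$ be a global field of characteristic $p>0$ and let $\G$ be a simply
connected, absolutely almost simple $K$-group. Let $S$ be a finite non-empty set
of places at each of which $\G$ splits. For $v\in S$, let $\T_v$ be a
$K_v$-split maximal torus. We put
$$G=\prod_{v\in S}\G(K_v)\quad\text{ and }\quad A=\prod_{v\in S}\T_v(K_v).$$
A {\it congruence lattice} is the intersection $\Gamma$ of $\G(K)$ with a compact
open subgroup of the adelic points of $\G$ outside $S$. The group $G$ acts on the
right on $X=\Gamma\bs G$ and preserves a probability measure $m$. The rank of the
action of $A$ is $\sum_{v\in S}\dim\T_v$.

\par Because $K_v$ has many closed subfields, the word ``algebraic'' has to be
taken in a wide sense. We call a probability measure $\nu$ on $X$
{\it homogeneous} if it is invariant under a closed subgroup $H$ of $G$, with
$A/(A\cap H)$ compact, and is carried by a single orbit of $H$. We call a measure
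{\it algebraic} if it is an average $\int_A\nu a\,d\lambda(a)$ of translates of a
homogeneous measure. Einsiedler, Lindenstrauss and Mohammadi [6] proved that
ergodic measures of positive entropy are of this form on quotients of $\SL_n$ by
lattices of inner type. This leaves the problem of deciding on which quotients
the hypothesis on entropy can be removed.

\par Some negative information comes from Diophantine approximation. Adiceam,
Nesharim and Lunnon [1] disproved the $t$-adic Littlewood conjecture in
characteristic $3$. After further work by several authors, Lai and Sprang [11]
disproved it in every odd characteristic. These results concern the lattice
$\SL_2(\F_q[t,t^{-1}])$. Huang and Shi [8] obtained a bounded non-closed orbit
for $\SL_4(\F_q[t])$ in characteristic $3$. All these examples rest on particular
power series, and their lattices are non-uniform and defined over $\F_q(t)$. They
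do not apply to compact quotients, such as the function field versions of the
tiling systems of Mozes [17]. Here is a special case of what we prove.
\vskip 0.3 cm
\noindent{\bf Example.} {\it Let $q$ be odd and let $\delta\in\F_q$ be a
non-square. Let $\G$ be the norm one group of the quaternion algebra over
$\F_q(t)$ defined by $i^2=\delta$, $j^2=t$, $ij=-ji$. Let $S$ consist of
$r\geq 2$ places other than $0$ and $\infty$, so that $\Gamma$ is an irreducible
cocompact lattice in a product of $r$ groups $\SL_2(K_v)$. Let $M$ be the maximal
compact subgroup of $A$. Then the action of $A/M=\Z^r$ on $X/M$ has uncountably
many minimal sets on which it is free.}
\vskip 0.3 cm
\par In this example, the quaternion algebra has a ring endomorphism which raises
$i$, $j$ and the scalars to the power $p$. Such an endomorphism gives maps $f$
between congruence quotients with $f(xa)=f(x)a^R$ for $a\in A$, where $R$ is a
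power of $p$. These maps divide entropy by $R$. We compose them with Hecke
translations to make their images well distributed, and we repeat the operation
infinitely often. The Frobenius map was used to produce unexpected invariant sets
and measures for Ledrappier's shift by Kitchens and Schmidt [10] and by
Einsiedler [3]. We also use averaging over Hecke correspondences, as in Burger
and Sarnak [2], and a Baire argument in the manner of Sigmund [19].

\par Section 2 collects general facts on the action of $A$. Section 3 constructs
the maps $f$ and proves two approximation results for them. Section 4 contains
the proof of the theorem, and Section 5 describes the cases which remain open.

\par We say that a set $Y\subset X$ is {\it Zariski full} if, whenever $Y$ lies
in a closed orbit of a closed subgroup $H$, every neighbourhood of $1$ in $H$ has
a Zariski dense projection to each factor $\G(K_v)$. For $a\in A$ we write
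$\Fix(a)=\{x\in X: xa=x\}$.
\vskip 0.3 cm
\noindent{\bf Theorem.} {\it Let $K$, $\G$, $S$, $A$ and $X=\Gamma\bs G$ be as
above. Assume that
$$\G\text{ is quasi-split over }K,\text{ or }p\text{ does not divide the order
of the centre of }\G.\eqno{(H)}$$
{\rm (a)} Every neighbourhood of $m$ contains uncountably many $A$-invariant
ergodic probability measures $\mu$ with the following properties. Every $a\in A$
has zero entropy for $\mu$, we have $\mu(\Fix(a))=0$ for every $a\in A$ which is
not central in $G$, and the support of $\mu$ is Zariski full. None of these
measures is algebraic.
\newline {\rm (b)} Assume that $X$ is compact, and let finitely many non-empty
open subsets of $X$ be given. There are uncountably many $A$-minimal sets $Y$
which meet all of them and have the following properties. Every $a\in A$ has zero
topological entropy on $Y$, no non-central $a\in A$ has a fixed point in $Y$, and
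$Y$ is Zariski full. Such a set carries no homogeneous measure. In particular it
contains no closed orbit of a closed subgroup $H$ with $A/(A\cap H)$ compact.}
\vskip 0.3 cm
\noindent{\bf Remark:} In $(H)$ the centre is regarded as a group scheme. Its
order is $n$ in type $A_{n-1}$ and at most $4$ in the other types. By Harder [7],
$X$ can be compact only in type $A_{n-1}$, so (b) covers all compact congruence
quotients with $p\nmid n$. There is no restriction on the genus of $K$, on the
number of places in $S$ or on the rank. Zariski fullness shows that our examples,
unlike that of Rees, lie in no closed orbit of a proper algebraic subgroup.

\vskip 0.5 cm
\noindent{\bf 2. Notation and general facts on the diagonal action}
\par We fix an embedding $\G\subset\SL_D$ over $K$, and we write $\G(O_v)$ for
the group of points with integral entries at $v$. For $j\geq1$, let $U_j$ be the
group of $g\in G$ which are congruent to $1$ modulo the $j$-th power of the
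maximal ideal at each $v\in S$. There are a constant $\kappa$ and, for each
$a\in A$, an integer $s(a)\geq 1$, such that
$$[U_1:U_j]\leq e^{\kappa j}\quad\text{ and }\quad
a^{-1}U_{j+s(a)}\,a\subset U_j\quad\text{ for }j\geq1.\eqno{(1)}$$
The letter $m$ denotes the invariant probability measure on any congruence
quotient. A {\it cell} of level $j$ is a set $xU_j$. The cells are compact and
open, and form a countable basis of the topology. The probability measures on $X$
form a Polish space, whose weak topology is defined by the masses of the cells.

\par We use three classical results.
\newline $(F_1)$ {\it Congruence lattices are lattices in $G$, and $\G(K)$
commensurates them} [13, Chap.~I].
\newline $(F_2)$ {\it Let $\Sigma$ be a finite set of places, disjoint from $S$,
containing a place at which $\G$ is isotropic. Then the elements of $\G(K)$ which
are integral outside $S\cup\Sigma$ are dense in $G$} (strong approximation [18]).
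\newline $(F_3)$ {\it We have $H^1(K,\G')=1$ for every simply connected
semisimple $K$-group $\G'$} [7].

\par The group $G$ is generated by its root subgroups, and each of them is
contracted by an element of $A$. By Mautner's lemma, $A$ is therefore ergodic for
$m$.

\par By an {\it average} of a function $\varphi$ we mean a finite convex
combination $\tilde\varphi$ of $A$-translates of $\varphi$. The mean ergodic
theorem shows that an $A$-invariant probability measure $\mu$ is ergodic if and
only if
$$\inf_{\tilde\varphi}\int|\tilde\varphi-\mu(\varphi)|\,d\mu=0\eqno{(2)}$$
for the indicator function $\varphi$ of every cell.

\par A {\it cell partition} $\PP$ consists of finitely many cells of the same
level and the complement of their union. If $\mu$ is $a$-invariant, its entropy
$\ent_\mu(a)$ is the supremum of the entropies $\ent_\mu(a,\PP)$ over the
countably many cell partitions. Suppose that $\mu=\int_A\nu b\,d\lambda(b)$, with
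$\nu$ invariant under $a$. By concavity,
$\ent_\mu(a,\PP)\geq\int\ent_{\nu b}(a,\PP)\,d\lambda(b)$. As $A$ is commutative,
all the measures $\nu b$ have the same entropy. Hence
$$\ent_\nu(a)>0\quad\Longrightarrow\quad\ent_\mu(a)>0.\eqno{(3)}$$

\par The sets $\Fix(a)$ are closed and $A$-invariant. Only countably many
$a\in A$ have a fixed point. Indeed, such an $a$ is conjugate to an element of
$\Gamma$, and only finitely many elements of $A$ have prescribed eigenvalues.

\par Let $\Lambda$ be a congruence lattice, and let $\Delta$ be a subgroup of
$\G(K)$ which contains $\Lambda$ and is dense in $G$. For $d\in\Delta$ we write
$\Lambda d\Lambda$ as a disjoint union of cosets $\Lambda d_1,\dots,\Lambda d_k$,
and we put
$$T_d\psi(\Lambda g)=\frac1k\sum_{i=1}^k\psi(\Lambda d_ig).$$
A {\it Hecke mean} is a finite convex combination of these operators. Hecke means
are stable under composition and commute with $G$. They preserve $m$, because
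$\psi\mapsto m(T_d\psi)$ is a $G$-invariant probability measure.
\vskip 0.3 cm
\noindent{\bf Lemma 1.} {\it Let $\psi$ be a bounded real $U_j$-invariant
function on $\Lambda\bs G$, let $\Omega\subset\Lambda\bs G$ be compact, and let
$\epsilon>0$. There is a Hecke mean $T$ such that $T\psi<m(\psi)+\epsilon$ on
$\Omega$.}
\vskip 0.2 cm
\noindent{\bf Proof:} Enumerate $\Delta$ as $(d_i)_{i\geq1}$ and put
$P=\sum2^{-i}T_{d_i}$. This is a Markov kernel on the countable set
$\Lambda\bs G/U_j$, with stationary probability $m$. All its transition
probabilities are positive, since $\Delta$ meets every open set $g'U_jg^{-1}$. By
the convergence theorem for Markov chains, $P^k\psi$ tends pointwise to
$m(\psi)$. The set $\Omega$ meets finitely many cells of level $j$, so
$P^k\psi<m(\psi)+\epsilon/2$ on $\Omega$ for some $k$. Finally $P^k$ is a
countable convex combination of operators $T_d$, hence a limit of Hecke means in
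the operator norm on bounded functions. \hfill$\square$
\vskip 0.3 cm
\par The next two lemmas are standard in substance. They allow us to recognize
non-algebraic measures.
\vskip 0.3 cm
\noindent{\bf Lemma 2.} {\it Let $\nu$ be a probability measure on $X$ which is
invariant under $a\in A$ and under some $u\neq1$ in $G$ such that
$a^{-k}ua^k\to1$ as $k\to+\infty$. Then $\ent_\nu(a)>0$.}
\vskip 0.2 cm
\noindent{\bf Proof:} Suppose that the entropy is zero, and let $\PP$ be a cell
partition of level $j$. Then, for every $k$, each atom of $\PP$ agrees modulo
$\nu$ with a set in the $\sigma$-algebra $\bigvee_{i\geq k}\PP a^{-i}$. If $k$ is
large, we have $xua^i\in xa^iU_j$ for all $x$ and all $i\geq k$. So every set in
this $\sigma$-algebra is $u$-invariant. As $u$ preserves $\nu$, every cell is
$u$-invariant modulo $\nu$. Thus $xu=x$ for almost every $x$. The same argument
applies to each $a^{-k}ua^k$. Almost every point is then fixed by a sequence of
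non-trivial elements tending to $1$. This is impossible, since stabilizers are
discrete. \hfill$\square$
\vskip 0.3 cm
\noindent{\bf Lemma 3.} {\it Let $\nu$ be a homogeneous measure, with group $H$.
Then either $\ent_\nu(a)>0$ for some $a\in A\cap H$, or $\nu(\Fix(a))>0$ for some
non-central $a\in A$.}
\vskip 0.2 cm
\noindent{\bf Proof:} Put $A'=A\cap H$. Assume first that $A'$ is open in $H$.
The orbit carrying $\nu$ is a countable union of $A'$-orbits, and one of them,
$yA'$, has positive mass. The quotient of $A'$ by the stabilizer of $y$ then has
finite Haar measure. As $A'$ is not compact, this stabilizer is infinite. It
contains a non-central element $a$, and $yA'\subset\Fix(a)$.

\par Assume now that $A'$ is not open in $H$. At each $v\in S$ we diagonalize
$\T_v$ in $K_v^D$. Since $A'$ is cocompact in $A$, we can choose $a\in A'$ at
which distinct weights of each $\T_v$ take distinct absolute values. Inspection
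of the matrix entries gives two facts about an element $g\in G$. If $a^{-k}ga^k$
is bounded for $k\geq0$, then it converges to an element which centralizes the
tori $\T_v$, that is, to an element of $A$. If it is bounded for $k\in\Z$, then
$g\in A$.

\par Take $g_i\in(H\cap U_1)\setminus A$ with $g_i\to1$. After passing to a
subsequence, and replacing $a$ by $a^{-1}$ if necessary, there is a least
$k_i\geq0$ with $a^{k_i+1}g_ia^{-k_i-1}\notin U_1$. We have $k_i\to\infty$. Let
$g\in H\cap U_1$ be a limit point of $a^{k_i}g_ia^{-k_i}$. Then
$aga^{-1}\notin U_1$, so that $g\notin A$, while $a^{-k}ga^k\in U_1$ for all
$k\geq0$. This last sequence converges to some $b\in A'$. The element $u=gb^{-1}$
of $H$ satisfies the hypothesis of Lemma 2, and so $\ent_\nu(a)>0$.
\hfill$\square$
\vskip 0.3 cm
\par We now reduce Zariski fullness to countably many open conditions. Fix a
non-empty compact open set $X_1\subset X$, with $X_1=X$ if $X$ is compact. We say
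that $Y\subset X$ is {\it $j$-full} if there are $y\in Y\cap X_1$ and
$g_1,\dots,g_l\in U_j$, with all $yg_i\in Y$, such that the following holds for
each $v\in S$: a polynomial over $K_v$ of degree at most $j$ in the matrix
entries, which vanishes at the $v$-components of all the $g_i$, vanishes on $\G$.
\vskip 0.3 cm
\noindent{\bf Lemma 4.} {\it If $Y$ is $j$-full, there are finitely many open
sets, each meeting $Y$, such that every set which meets all of them is $j$-full.
If $Y$ is $j$-full for every $j$, then $Y$ is Zariski full.}
\vskip 0.2 cm
\noindent{\bf Proof:} The condition on $(g_1,\dots,g_l)$ says that certain
evaluation maps on finite-dimensional spaces are injective. So it is open. For
the first assertion we take the sets $yU_k$ and $yg_iU_k$, with $k$ large.

\par Now let $Y$ lie in a closed orbit $xH$. We claim that, for $j$ large, the
conditions $y\in xH\cap X_1$, $g\in U_j$ and $yg\in xH$ imply $g\in H$. Otherwise
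there are such pairs $(y_i,g_i)$ with $g_i\notin H$, $g_i\to1$ and
$y_i\to y\in xH$. The orbit map $H\to yH$ is open, because the orbit is closed.
Hence $y_i=yh_i$ and $y_ig_i=yh_i'$, where $h_i,h_i'\in H$ tend to $1$. The
stabilizer of $y$ is discrete, so $h_ig_i=h'_i$ for large $i$, a contradiction.
By the claim, for all large $j$ the elements which witness $j$-fullness lie in
$H\cap U_j$. The second assertion follows. \hfill$\square$

\vskip 0.5 cm
\noindent{\bf 3. Frobenius maps between congruence quotients}
\par Hypothesis $(H)$ enters only through the following statement.
\vskip 0.3 cm
\noindent{\bf Proposition 1.} {\it There are a power $Q>1$ of $p$, a
$K$-homomorphism $\Phi:\G\to\G$ and an element $c\in G$ with the following
properties. The map $\Phi$ is bijective on geometric points, its differential is
zero, and $\Phi(a)=ca^Qc^{-1}$ for all $a\in A$.}
\vskip 0.2 cm
\noindent{\bf Proof:} Let $\G_0$ be the quasi-split inner form of $\G$, let
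$\mathbf Z$ be its centre and let $\G_0^{\rm ad}$ be its adjoint group. The group
$\G_0$ is obtained from a Chevalley group over $\F_p$ by twisting with
automorphisms which preserve a pinning. These commute with the Frobenius
endomorphism of the Chevalley group. The latter therefore defines
$K$-endomorphisms of $\G_0$ and $\G_0^{\rm ad}$, both denoted by $\Fr$. On the
standard maximal torus, and hence on $\mathbf Z$, we have $\Fr(z)=z^p$. If
$\G=\G_0$, we take $\Phi=\Fr$ and $Q=p$.

\par Otherwise $\mathbf Z$ is \'etale, and $\G$ is the twist of $\G_0$ by a
Galois cocycle $\xi$ with values in $\G_0^{\rm ad}(K^{\rm sep})$. By $(F_3)$,
applied to the inner twists of $\G_0$, the coboundary map
$$\partial:H^1(K,\G_0^{\rm ad})\longrightarrow H^2(K,\mathbf Z)$$is injective. Choose $Q=p^e>1$ congruent to $1$ modulo the order of $\mathbf Z$.
Then $\partial(\Fr^e\xi)=Q\,\partial(\xi)=\partial(\xi)$. So there is
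$b\in\G_0^{\rm ad}(K^{\rm sep})$ with
$\Fr^e(\xi_\sigma)=b^{-1}\xi_\sigma\sigma(b)$ for all $\sigma$. This relation
says that $\Phi=\Int(b)\circ\Fr^e$ commutes with the twisted Galois action
$x\mapsto\Int(\xi_\sigma)(\sigma x)$. Thus $\Phi$ is a $K$-endomorphism of $\G$.
In both cases it is bijective on geometric points and has zero differential.

\par Let $v\in S$. Over $K_v^{\rm sep}$, the torus $\T_v$ is conjugate to the
standard one. So the restriction of $\Phi$ to $\T_v$ is the $Q$-th power map
followed by an inner automorphism. Its image is a $K_v$-split maximal torus, hence
of the form $c_v\T_vc_v^{-1}$ with $c_v\in\G(K_v)$. Then
$c_v^{-1}\Phi(a)c_v=w(a^Q)$ on $\T_v$, for an element $w$ of the Weyl group.
Since $\G$ splits at $v$, this element has a representative in $\G(K_v)$, which
we absorb into $c_v$. We take $c=(c_v)_{v\in S}$. \hfill$\square$
\vskip 0.3 cm
\par We define an injective continuous endomorphism of $G$ by
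$F(g)=c^{-1}\Phi(g)c$. We also put $c_N=cF(c)\cdots F^{N-1}(c)$, with $c_0=1$.
Then
$$F(a)=a^Q\ \text{ on }A,\qquad\Phi^N(g)=c_NF^N(g)c_N^{-1},\qquad
c_{N+N'}=c_NF^N(c_{N'}).\eqno{(4)}$$
Since the differential of $\Phi$ is zero, the entries of $\Phi(g)-1$ can be
written as polynomials over $K$ in the entries of $g-1$, without constant or
linear terms. This has two consequences. First, $\Phi$ maps $\G(O_v)$ into itself
for almost all $v$. Secondly, at any place, $\Phi$ maps each sufficiently small
principal congruence subgroup $V$ into itself, and $\Phi^N(V)$ shrinks to $1$ as
$N\to\infty$. For the same reason there is an index $j_0$ such that
$$F^N(U_{j_0})\text{ shrinks to }1\text{ as }N\to\infty.\eqno{(5)}$$

\par Let $\Lambda$ and $\Lambda'$ be congruence lattices. Let $N\geq0$ and
$d\in\G(K)$ satisfy $d\Phi^N(\Lambda')d^{-1}\subset\Lambda$. By (4), the formula
$$f(\Lambda'g)=\Lambda\,d\,c_NF^N(g)\eqno{(6)}$$
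defines a continuous map $\Lambda'\bs G\to\Lambda\bs G$. We call it a
{\it Frobenius map} of {\it exponent} $R=Q^N$. For given $\Lambda$, $N$ and $d$,
the condition on $\Lambda'$ holds as soon as $\Lambda'$ is small enough, because
$\Phi$ is continuous on adelic points. We have
$$f(xg)=f(x)F^N(g)\ \text{ for }g\in G,\qquad f(xa)=f(x)a^R\ \text{ for }a\in A.
\eqno{(7)}$$
By (4), the composite of the maps attached to $(d,N)$ and $(d',N')$ is the
Frobenius map attached to $(d\Phi^N(d'),N+N')$.

\par The group $A^R$ of $R$-th powers is closed and cocompact in $A$. Choose a
compact set $C_R\subset A$ with $A=A^RC_R$, and a probability measure $\lambda_R$
on $C_R$ which projects to the Haar measure of $A/A^R$. To $f$ we attach
$$Y(f)=f(\Lambda'\bs G)A=f(\Lambda'\bs G)C_R\quad\text{ and }\quad
\mu_f=\int(f_*m)\,b\;d\lambda_R(b).$$
The measure $\mu_f$ does not change when $\Lambda'$ is made smaller. It is
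$A$-invariant, it is carried by $Y(f)$, and its support contains $Y(f)$. It is
ergodic: if $E$ is an $A$-invariant Borel set, then so is $f^{-1}(E)$, and
$\mu_f(E)=m(f^{-1}(E))$.
\vskip 0.3 cm
\noindent{\bf Lemma 5.} {\it Let $h:\Lambda\bs G\to X$ be a Frobenius map of
exponent $R=Q^N$.
\newline {\rm (i)} If $a\in A$ and $\mu$ is an $a$-invariant probability measure
carried by $Y(h)$, then $\ent_\mu(a)\leq\kappa s(a)/R$.
\newline {\rm (ii)} Some element of $A^R$ has positive entropy for $h_*m$.
\newline {\rm (iii)} If $a\in A$ is not central, then $\mu_h(\Fix(a))=0$.
\newline {\rm (iv)} If $Y(h)$ meets $X_1$, then it is $j$-full for every $j$.}
\vskip 0.2 cm
\noindent{\bf Proof:} (i) Let $\PP$ be a cell partition of level $j$ and let
$\epsilon>0$. Choose a compact set $\Omega\subset\Lambda\bs G$ with
$\mu(h(\Omega)C_R)>1-\epsilon$. Choose $\ell$ so large that
$$(ba^i)^{-1}F^N(U_\ell)\,ba^i\subset U_j\quad\text{ for }b\in C_R\text{ and }
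0\leq i<R.$$
Let $u\in U_{\ell+ns(a)}$ and $0\leq k<n$. By (1), the element $u_k=a^{-k}ua^k$
lies in $U_\ell$. By (7), for $b\in C_R$ and $0\leq i<R$, we get
$$h(xu)\,b\,a^{kR+i}=h(xa^k)F^N(u_k)\,ba^i\in h(x)\,b\,a^{kR+i}U_j.$$
So the atoms of $\PP$ visited by $h(x)b$ during the first $nR$ steps depend only
on $xU_{\ell+ns(a)}$ and on $b(A\cap U_j)$. By (1), the points of $h(\Omega)C_R$
have at most $Be^{\kappa s(a)n}$ such itineraries, with $B$ independent of $n$.
The Shannon entropy of the partition into itineraries of length $nR$ is therefore
at most
$$\log2+\log B+\kappa s(a)n+\epsilon nR\log|\PP|.$$
We divide by $nR$, and let $n\to\infty$ and then $\epsilon\to0$.

\par (ii) Take $u\neq1$ in a root subgroup and $a\in A$ with $a^{-k}ua^k\to1$. By
(7), the measure $h_*m$ is invariant under $a^R$ and under $F^N(u)\neq1$. Lemma 2
applies to this pair.

\par For the two remaining assertions, we note that the image under $F^N$ of an
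open subgroup of $\G(K_v)$ is Zariski dense in $\G$.

\par (iii) The set $h^{-1}(\Fix(a))$ is closed and $A$-invariant. If it has
positive measure, it is the whole space, by ergodicity. Fix $y$ in the image of
$h$. By (7), all the elements $F^N(g)aF^N(g)^{-1}$ then fix $y$. The stabilizer of
$y$ is discrete, so they are equal to $a$ for $g$ near $1$. By Zariski density,
$a$ is central.

\par (iv) Let $y=h(x)b\in X_1$, with $b\in A$. By (7), $Y(h)$ contains
$y\,b^{-1}F^N(G)b$. The group $b^{-1}F^N(G)b\cap U_j$ has Zariski dense
projections, so it contains a finite set $\{g_1,\dots,g_l\}$ of the required
kind. \hfill$\square$
\vskip 0.3 cm
\par The next two propositions show that the exponent can be increased at will
while $\mu_h$, or $Y(h)$, changes very little.
\vskip 0.3 cm
\noindent{\bf Proposition 2.} {\it Let $h:\Lambda\bs G\to X$ be a Frobenius map
and let $N\geq1$. Then $\mu_h$ is a limit of measures $\mu_{h\circ f}$, where $f$
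is a Frobenius map of exponent $Q^N$ with values in $\Lambda\bs G$.}
\vskip 0.2 cm
\noindent{\bf Proof:} Let $R$ be the exponent of $h$. For an $A$-invariant
probability measure $\nu$ on $\Lambda\bs G$, put
$L(\nu)=\int(h_*\nu)b\,d\lambda_R(b)$. The map $L$ is continuous and
$L(m)=\mu_h$. Moreover $L(\mu_f)=\mu_{h\circ f}$. Indeed, by (7), the left side
is obtained by averaging $h_*f_*m$ first over $A^R/A^{RQ^N}$ and then over
$A/A^R$. So it suffices to show that $m$ is a limit of measures $\mu_f$.

\par Let $\varphi_1,\dots,\varphi_l$ be indicator functions of cells of
$\Lambda\bs G$, and let $\epsilon>0$. By (2) there are averages
$\tilde\varphi_i$ such that
$$\psi=\sum_{i=1}^l|\tilde\varphi_i-m(\varphi_i)|$$
satisfies $m(\psi)<\epsilon$. This function is bounded and invariant under some
$U_j$. For every $A$-invariant probability measure $\nu$ we have
$$\sum_{i=1}^l|\nu(\varphi_i)-m(\varphi_i)|\leq\nu(\psi).\eqno{(8)}$$

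\par For $d\in\G(K)$, let $f_d$ be the map (6). Apply Lemma 1, with
$\Delta=\G(K)$, to a compact set whose $\mu_{f_1}$-measure is close enough to $1$.
We obtain a Hecke mean $T$ with $\mu_{f_1}(T\psi)<3\epsilon$. Write
$T\psi(\Lambda g)=\sum w_k\psi(\Lambda d_kg)$, a finite convex combination. We may
define $f_1$ and all the $f_{d_k}$ on the same quotient $\Lambda'\bs G$. Then (6)
gives
$$\sum_kw_k\,\mu_{f_{d_k}}(\psi)=\mu_{f_1}(T\psi)<3\epsilon.$$
Hence $\mu_{f_{d_k}}(\psi)<3\epsilon$ for some $k$, and (8) gives the result.
\hfill$\square$
\vskip 0.3 cm
\par To construct minimal sets we must control every orbit. The approximation just
obtained does not suffice, because $\Lambda'$ depends on $T$ and shrinks as the
precision increases. The contraction of congruence subgroups by $\Phi$ lets us
keep a single lattice throughout.
\vskip 0.3 cm
\noindent{\bf Proposition 3.} {\it Assume that $X$ is compact. There is a
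congruence lattice $\Lambda\subset\Gamma$ for which $X_0=\Lambda\bs G$ has the
following property. Let $W_1,\dots,W_l$ be non-empty open subsets of $X_0$. For
every large $N$ there is a Frobenius map $f:X_0\to X_0$, of exponent $Q^N$, such
that for every $x\in X_0$ the orbit $f(x)A$ meets all the $W_i$.}
\vskip 0.2 cm
\noindent{\bf Proof:} Take a finite set $\Sigma$ as in $(F_2)$, so large that
$\Phi$ maps $\G(O_v)$ into itself for $v\notin S\cup\Sigma$. Let $\Delta$ be the
group of elements of $\G(K)$ which are integral outside $S\cup\Sigma$. For
$v\in\Sigma$, take a principal congruence subgroup $V_v$ such that $\Phi^N(V_v)$
shrinks to $1$. Put
$$\Lambda=\{\gamma\in\Delta:\gamma\in V_v\text{ for all }v\in\Sigma\}.$$
If $\Sigma$ is large enough and the $V_v$ are small enough, then
$\Lambda\subset\Gamma$. For each $d\in\Delta$, we check place by place that
$$d\,\Phi^N(\Lambda)\,d^{-1}\subset\Lambda\quad\text{ for all large }N.
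\eqno{(9)}$$

\par Cover $X_0$ by cells $\Lambda g_1U_{j_0},\dots,\Lambda g_nU_{j_0}$, with
$j_0$ as in (5). We may assume that the $W_i$ are cells. By ergodicity, each open
set $W_iA$ has full measure. So there is a finite set $B\subset A$ such that
$$E=X_0\setminus\bigcap_{i=1}^lW_iB$$
has measure less than $1/(2n)$. The set $E$ is compact and open, hence invariant
under some $U_j$. By $(F_2)$ and Lemma 1, there are finitely many $d_k\in\Delta$
and weights $w_k\geq0$, of sum $1$, such that
$$\sum_kw_k\,1_E(\Lambda d_kg)<\frac1n\quad\text{ for every }g\in G.\eqno{(10)}$$

\par None of these choices depends on $N$. Now let $N$ be so large that (9) holds
for all the $d_k$ and that $F^N(U_{j_0})\subset U_j$. We apply (10) to the $n$
elements $g=c_NF^N(g_i)$ and add the inequalities. The total is less than $1$. So
there is an index $k$ such that
$$\Lambda\,d_k\,c_NF^N(g_i)\notin E\quad\text{ for }1\leq i\leq n.$$
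Let $f:X_0\to X_0$ be the Frobenius map attached to $(d_k,N)$. By (7), it maps
$\Lambda g_iU_{j_0}$ into $f(\Lambda g_i)U_j$, which is disjoint from $E$. Thus
$f(X_0)$ is contained in $W_iB$ for every $i$. \hfill$\square$

\vskip 0.5 cm
\noindent{\bf 4. Proof of the theorem}
\vskip 0.2 cm
\noindent{\bf Proof of (a):} Let $\mathcal M$ be the closure, in the space of
probability measures on $X$, of the set of all $\mu_h$, where $h$ is a Frobenius
map with values in $X$. It consists of $A$-invariant measures. It contains $m$,
which comes from the identity map. Let $\mathcal U$ be an open neighbourhood of
$m$ in $\mathcal M$, contained in the given neighbourhood, on which
$\mu(X_1)>0$. This is a Baire space in which the measures $\mu_h$ are dense. We
show that each required property holds on a residual subset of $\mathcal U$.

\par\noindent $\bullet$ {\it Ergodicity.} For a fixed cell and a fixed $k\geq1$,
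the condition that the infimum in (2) is less than $1/k$ is open. It holds for
every $\mu_h$.

\par\noindent $\bullet$ {\it Entropy.} Fix $a\in A$, a cell partition $\PP$ of
level $j$, and $k\geq1$. The atoms of $\PP$ are open and closed, so
$\mu\mapsto\ent_\mu(a,\PP)$ is an infimum of continuous functions. Hence the
condition $\ent_\mu(a,\PP)<1/k$ is open. By Proposition 2, every $\mu_h$ is a
limit of measures $\mu_{h\circ f}$ of any prescribed large exponent. By
Lemma 5(i), the condition is therefore dense. It depends on $a$ only modulo
$A\cap U_j$, so there are only countably many such conditions.

\par\noindent $\bullet$ {\it Fixed points.} For non-central $a$, the condition
$\mu(\Fix(a))<1/k$ is open, because $\Fix(a)$ is closed. It holds for every
$\mu_h$, by Lemma 5(iii). Only countably many $a$ have to be considered.

\par\noindent $\bullet$ {\it Support.} Fix $j$. If $\mu_h\in\mathcal U$, then its
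support is $j$-full, by Lemma 5(iv). Giving positive mass to an open set is an
open condition. So, by Lemma 4, all measures near $\mu_h$ have $j$-full support.
This property thus holds on a dense open subset of $\mathcal U$. By Lemma 4
again, the support is Zariski full on a residual subset.

\par Let $\mathcal R$ be the intersection of these residual sets. If $\mathcal R$
were countable, Baire's theorem would show that one of its points is isolated in
$\mathcal U$. This point would be some $\mu_h$. But $\mu_h$ has positive entropy,
by Lemma 5(ii) and (3). So $\mathcal R$ is uncountable.

\par Finally, suppose that $\mu\in\mathcal R$ is an average of $A$-translates of a
homogeneous measure $\nu$, with group $H$. By (3), every element of $A\cap H$ has
zero entropy for $\nu$. As $\Fix(a)$ is $A$-invariant, we also have
$\nu(\Fix(a))=\mu(\Fix(a))=0$ for every non-central $a$. This contradicts
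Lemma 3. \hfill$\square$
\vskip 0.3 cm
\noindent{\bf Proof of (b):} Let $(Z_j)_{j\geq1}$ be any sequence of closed
$A$-invariant sets, possibly empty, on which every element of $A$ has zero
topological entropy. We shall construct a set $Y$ with the stated properties which
is disjoint from all the $Z_j$. This proves both that such sets exist and that
they cannot be listed in a sequence. Let $(a_j)_{j\geq1}$ be a sequence of
non-central elements of $A$ which includes all those having a fixed point.

\par Let $X_0$ be given by Proposition 3, and let $h_1:X_0\to X$ be the natural
projection. We construct Frobenius maps $h_j:X_0\to X$ by induction, and we put
$Y_j=Y(h_j)$. These sets are compact and $A$-invariant, and $Y_1=X$. When $h_j$ is
known, let $\mathcal W_j$ be the finite family made of the following open subsets
of $X$:
\newline $(\alpha)$ the cells of level $j$ which meet $Y_j$;
\newline $(\beta)$ the sets $X\setminus\Fix(a_j)$ and $X\setminus Z_j$;
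\newline $(\gamma)$ the sets attached by Lemma 4 to $Y_j$, which is $j$-full by
Lemma 5(iv);
\newline $(\delta)$ if $j=1$, the open sets given in the statement.

\par Each of these sets meets $Y_j$. For $X\setminus\Fix(a_j)$, this follows from
Lemma 5(iii). For $X\setminus Z_j$, it follows from Lemma 5(ii) and the
variational principle. Hence, for each $W\in\mathcal W_j$, the open set
$h_j^{-1}(WA)$ is non-empty. We apply Proposition 3 to these subsets of $X_0$, and
obtain a Frobenius map $f_j:X_0\to X_0$ of exponent at least $Q$. We put
$$h_{j+1}=h_j\circ f_j.$$
Then $Y_{j+1}\subset Y_j$. For $x\in X_0$ and $W\in\mathcal W_j$, there is
$b\in A$ with $h_j(f_j(x)b)\in WA$. By (7), this gives $h_{j+1}(x)\in WA$.
Therefore
$$\text{every $A$-orbit in }Y_{j+1}\text{ meets every }W\in\mathcal W_j.
\eqno{(11)}$$

\par Let $Y=\bigcap_jY_j$. This set is non-empty, compact and $A$-invariant, and
(11) applies to its orbits for every $j$. If $y,y'\in Y$, then by $(\alpha)$ the
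orbit $yA$ meets $y'U_j$ for all $j$. So $Y$ is minimal. Since $\Fix(a_j)$ and
$Z_j$ are $A$-invariant, $(\beta)$ shows that $Y$ is disjoint from them. By
$(\gamma)$ and Lemma 4, $Y$ is Zariski full. By $(\delta)$, it meets the given
open sets.

\par The exponent of $h_j$ tends to infinity. So, by Lemma 5(i), every
$a$-invariant probability measure on $Y$ has zero entropy, for every $a\in A$. By
the variational principle, the topological entropy of $a$ on $Y$ is zero. Lemma 3
now shows that $Y$ carries no homogeneous measure. Finally, a closed orbit $xH$ in
$X$ is a compact quotient of $H$ by a discrete subgroup, so it carries an
$H$-invariant probability measure. If $A/(A\cap H)$ is compact, such an orbit
cannot lie in $Y$. \hfill$\square$
\vskip 0.3 cm
\par The Example follows from (b), since the quaternion algebra is a division
algebra and the centre of $\G$ has order $2$. Indeed, if $y\in Y$ and $ya\in yM$,
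then $ab^{-1}$ fixes $y$ for some $b\in M$. So $ab^{-1}$ is central, and $a\in M$.

\vskip 0.5 cm
\noindent{\bf 5. Last comments}
\par The maps of Proposition 3 can be viewed as substitutions. A point of $X_0$
determines an apartment in a product of buildings, taken modulo $\Lambda$, and $f$
replaces each chamber by a block of chambers which is $R$ times as wide. A fixed
point of $f$ satisfies an equation $g=d\,c_NF^N(g)$ with $d\in\G(K)$. In rank one,
equations of this shape define the algebraic power series whose continued
fractions were studied by Mills and Robbins [16]. Our minimal sets come from an
infinite sequence of different substitutions.

\par Two cases in positive characteristic are not settled here. The first is that
of groups which fail $(H)$, the simplest being the norm one group of a division
algebra of degree $p$. Frobenius splits such an algebra, so Proposition 1 is not
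available. The second concerns non-compact quotients. There, part (a) gives no
bound on the support of the measures, so it produces no bounded orbit. In
particular, it does not decide Littlewood's conjecture over a finite field, nor
its $t$-adic version in characteristic $2$.

\vskip 0.5 cm
\end{document}
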